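\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\W}{\Omega}
\newcommand{\B}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\e}{\epsilon}
\newcommand{\dbar}{\overline\partial}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}

\title[Gleason's problem]{On Gleason's problem for convex domains in $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study division in the algebra of bounded holomorphic functions on a convex domain. We prove that Gleason's problem has a negative answer on an explicit bounded convex domain in $\C^n$ for every $n\ge5$. On this domain the spectrum of $H^\infty$ even has more than one point over an interior point.
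\end{abstract}
\maketitle

\section{Introduction}

Let $\W$ be a bounded domain in $\C^n$. Supnorm estimates for $\dbar$ matter largely because they turn local constructions with bounded holomorphic functions into global ones. The first test of this principle is Gleason's problem \cite{Gl}: to divide a bounded holomorphic function that vanishes at an interior point by the coordinate functions. On strongly pseudoconvex domains it is solved by means of such estimates \cite{KN}. On convex domains the estimates are known in finite type \cite{DFF} and for some domains of infinite type in $\C^2$, by Forn\ae ss, Lee and Zhang \cite{FLZ} and Khanh \cite{Kh}. On pseudoconvex domains they can fail \cite{Si}, even in finite type \cite{Du}.

Gleason's problem has seemed more robust on convex domains. Leibenson solved it, with no condition on the type, when the boundary is $C^2$ (see \cite{He}). This was extended to $C^{1+\e}$ boundaries in \cite{Gr,BF1,LW}. Grang\'e \cite{Gr} showed that Leibenson's particular solution can be unbounded when the boundary is only $C^1$. The counterexamples of Backlund and F\"allstr\"om \cite{BF2} are not convex. To our knowledge the question for general convex domains has remained open. We answer it in the negative.

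\subsection{Convex domains with corners}

\begin{problem}
Let $\W\subset\C^n$ be a bounded convex domain and $p\in\W$. Is every $f\in H^\infty(\W)$ with $f(p)=0$ of the form $\sum_j(z_j-p_j)g_j$ with $g_j\in H^\infty(\W)$?
\end{problem}

The answer would be yes if $\dbar$ had supnorm estimates on $\W$ in all degrees, by the Koszul complex argument of \cite{Ho}. Moreover, Leibenson's functions $g_j(z)=\int_0^1\partial_jf(p+t(z-p))\,dt$ always solve the equation, and they grow at most logarithmically. Nevertheless the answer is no for the following domain.

\begin{example}\label{ex}
Identify $\C^3$ with the symmetric $2\times2$ matrices $Z=(z_{jk})$, with the operator norm. Put
\[
\W=\{(Z,w)\in\C^3\times\C^2:\ \|Z\|<1,\ \ \|Z\|+|w_1|<2,\ \ \|Z\|+|w_2|<2\},
\]
and let $p$ be the point $Z=0$, $w=(1,1)$. Thus $\W$ is the unit ball of a norm on $\C^5$.
\end{example}

\begin{thm}\label{main}
For the domain in Example \ref{ex} there is $f\in H^\infty(\W)$ with $f(p)=0$ such that the equation
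\begin{equation}\label{bez}
z_{11}g_1+z_{22}g_2+z_{12}g_3+(w_1-1)g_4+(w_2-1)g_5+(1-f)g_6=1
\end{equation}
has no solution $g_1,\dots,g_6\in H^\infty(\W)$. Consequently:
\begin{enumerate}
\item $f$ is not in the ideal of $H^\infty(\W)$ generated by the coordinate functions centred at $p$, nor in its closure;
\item $H^\infty(\W)$ has a character which agrees with evaluation at $p$ on polynomials and takes the value $1$ at $f$;
\item in $A(\W)=H^\infty(\W)\cap C(\overline\W)$ the maximal ideal at $p$ is not finitely generated.
\end{enumerate}
Statements {\rm(1)--(3)} also hold on the product of $\W$ with any polydisc.
\end{thm}

By (2), the cluster value theorem (see \cite{ACGLM}) fails at an interior point of the ball of a five-dimensional normed space. The six functions in \eqref{bez} are bounded away from zero jointly, so the corona theorem fails on this convex domain too. See \cite{FS} for pseudoconvex examples and \cite{BW} for the corona problem on convex domains. We do not settle the Problem for $n\le4$ or for $C^1$ boundaries.

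The idea is as follows. Infinitely many boundary discs of the matrix ball pass through each point of its Shilov boundary. Along each of them one can solve $z_{11}g_1+z_{22}g_2+z_{12}g_3=1$, but these solutions cannot all agree where the discs cross. We use $w$ as a holomorphic parameter to force them to agree approximately. Dividing by $w_j-1$ does not help, because the whole construction takes place near $w=(1,1)$. The averaging over roots of unity and the final pairing of two families of discs are inspired by Cole's Riemann surface (see \cite{Ga}). The lacunary products in Section 3 are Riesz products.

The paper is organized as follows. Section 2 contains three elementary lemmas. In Section 3 we prove the main tool, a gluing theorem for $H^\infty$ of the bidisc. In Section 4 we apply it to Example \ref{ex}.

\section{Background Results}

We write $\D$ for the unit disc, $\T$ for the unit circle and $m$ for normalized Lebesgue measure on $\T$ or $\T^2$. Let $\B$ be the closed unit ball of $H^\infty(\D^2)$, and put $\nu(h)=\int h\,d\nu$. A measure or density on $\T^2$ \emph{represents} a point or a measure in $\D^2$ if the two agree on polynomials. A density then agrees with it on all of $H^\infty(\D^2)$.

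\subsection{Averaging over roots of unity}

Put $x^n=(x_1^n,x_2^n)$ and $U_n=\{\omega\in\T^2:\omega^n=(1,1)\}$. Products and exponentials of pairs are taken coordinatewise. We often use that $\int\Psi(x,x^n)\,dm\to\iint\Psi\,dm\,dm$ for continuous $\Psi$ on $\T^2\times\T^2$.

\begin{lem}\label{avg}
Let $\beta\ge0$ be continuous on $\T^2$. To each $h\in\B$ and each $n$ one can assign $H\in H^\infty(\D^2)$ with $\|H\|_\infty\le\int\beta\,dm$ such that, as $n\to\infty$ and uniformly in $h$,
\begin{align}
n^{-2}\sum_{\omega\in U_n}\beta(\omega)h(\omega e^{i\Lambda/n})&=H(e^{i\Lambda})+o(1),\label{avga}\\
\int h(x)\beta(x)\varrho(x^n)\,dm&=\int H\varrho\,dm+o(1),\label{avgb}
\end{align}
for each fixed $\Lambda\in\C^2$ with $\im\Lambda_1,\im\Lambda_2>0$ and each fixed continuous $\varrho$.
\end{lem}

\begin{proof}
Let $\beta'$ be the Fej\'er mean of $\beta$ of order about $n^{1/4}$. Replacing $\beta$ by $\beta'$ changes the left sides by $o(1)$. For $u\in\T^2$ put $H(u)=n^{-2}\sum_{x^n=u}\beta'(x)h(x)$. Then $|H|\le\int\beta\,dm$, and \eqref{avgb} holds exactly for $\beta'$. The Fourier coefficients of $H$ are $\widehat{\beta'h}(nk)$, $k\in\Z^2$. They vanish unless $k_1,k_2\ge0$, so $H\in H^\infty$.

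For a monomial $x^{-l}$ in place of $\beta'$ we get $H(u)=\sum_{k\ge0}\hat h(l+nk)u^k$, and the left side of \eqref{avga} is $e^{i\Lambda\cdot l/n}H(e^{i\Lambda})$. Summing over the monomials of $\beta'$ gives an error $O(n^{-1/4})$.
\end{proof}

Suppose $\varrho$ represents the origin. Comparing \eqref{avgb} for $\varrho$ and for the constant $1$, we get for every continuous $\beta$
\begin{equation}\label{avgc}
\int h(x)\beta(x)\varrho(x^n)\,dm=\int h\beta\,dm+o(1).
\end{equation}

\subsection{Functions analytic along real lines}

The next lemma is a real variable form of Bohr's inequality for the linear coefficients of a bounded function on a polydisc. Let $\mathbf e_1,\dots,\mathbf e_M$ be the standard basis of $\R^M$.

\begin{lem}\label{bohr}
Let $a$ be a function on the rational points of $(-4,4)^M$. Suppose that for all rational $t,t'$ with $|t_j|+|t'_j|<4$, the function $s\mapsto a(t+st')$ on $\mathbb Q\cap(-1,1)$ extends to a holomorphic function on $\D$ bounded by $1$. Then $\sum_j|a(\mathbf e_j)-a(0)|\le1$.
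\end{lem}

\begin{proof}
By the Schwarz lemma $a$ is locally Lipschitz. It therefore extends continuously, and the hypothesis holds for all real $t,t',s$. After mollifying we may assume that $a$ is smooth and that the hypothesis holds with $4$ replaced by some $\rho$ as close to $4$ as we wish.

Then $a(st)=\sum_kP_k(t)s^k$, where the Taylor polynomial $P_k$ is homogeneous of degree $k$ and $|P_k|\le1$ on $[-\rho,\rho]^M$. The top coefficient of the trigonometric polynomial $P_k(t\cos\phi+t'\sin\phi)$ is $2^{-k}P_k(t-it')$. So $|P_k|\le2^k$ on the complex polydisc of radius $\rho$. Averaging over the $k$-th roots of unity in each variable leaves only $\sum_jP_k(\mathbf e_j)z_j^k$. Hence $\sum_j|P_k(\mathbf e_j)|\le(2/\rho)^k$. Sum over $k\ge1$ and let $\rho\to4$.
\end{proof}

\subsection{Functions of one linear form}

\begin{lem}\label{ridge}
Let $\xi_1,\dots,\xi_M$, $M\ge3$, be linear forms on $\R^3$ with integer coefficients, any three of which are independent. There is a polynomial $P$ with $P(0)=0$, $P(1)=1$ and $|P|\le1$ on $\D$, such that the functions $e_j=P(e^{i\xi_j})$ and their mean $e_0$ satisfy $\sum_{j=1}^M|e_j-e_0|\le5$ on $\R^3$.
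\end{lem}

\begin{proof}
Choose integers $K,A\ge2$ such that each $K\xi_j$ is an integer combination of any three of the forms, with coefficients whose moduli sum to at most $A$. Let $\langle s\rangle$ be the distance from $s$ to $2\pi\Z$. Put $\eta=1/(4M)$ and $P_0(u)=(u+\dots+u^N)/N$. Then $|P_0(e^{is})|\le\eta$ if $\langle s\rangle\ge\delta:=\pi/(\eta N)$, and $|P_0(e^{is})-1|\le\eta$ if $\langle s\rangle\le\delta':=\eta/N$. Define
\[
P(u)=\frac1L\sum_{l=0}^{L-1}P_0(u^{K^l}),\qquad L=\Big\lfloor\log_K\frac{\pi}{A\delta}\Big\rfloor.
\]

Fix $x\in\R^3$ and let $r_l=\max_j\langle K^l\xi_j(x)\rangle$. Call $l$ bad if $r_l>\delta'$ and $\langle K^l\xi_j(x)\rangle\le\delta$ for at least three $j$. In that case $r_{l+1}\le A\delta$. If $l_0$ is the first bad index, the choice of $L$ gives $r_{l+1}=Kr_l$ for $l_0<l<L$. Any later bad index has $\delta'<r_l\le A\delta$. So there are at most $2+\log_2(A\pi/\eta^2)$ bad indices, which is at most $\eta L$ for large $N$.

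For a good $l$, the numbers $P_0(e^{iK^l\xi_j(x)})$ are all within $\eta$ of $1$, or all but two are within $\eta$ of $0$. Their deviations from their mean then sum to at most $4+2M\eta$. For a bad $l$ the sum is at most $2M$. Averaging over $l$ gives $4+4M\eta=5$.
\end{proof}

\section{Gluing level sets on the bidisc}

In this section $E$ is a finite-dimensional complex normed space with open unit ball $B$. We fix a Euclidean norm $|\cdot|\ge\|\cdot\|$ on $E$. Let $\OO$ be the space of $E$-valued maps holomorphic near $\overline\D{}^2$. We call $(c_0,c_1,\dots,c_M)$ a \emph{cube} if $c_0+\sum_jt_j(c_j-c_0)\in B$ for all complex $t_j$ with $|t_j|\le4$.

\begin{thm}\label{cubes}
Let finitely many cubes and $\theta>0$ be given. There are $F\in\OO$ with $F(\overline\D{}^2)\subset B$ and, for each point $c$ occurring in the cubes, a finitely supported probability measure $\nu_c$ on $\D^2$, such that $\|F-c\|<\theta$ on $\supp\nu_c$ and each of the cubes satisfies
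\begin{equation}\label{cube}
\sum_{j=1}^M|\nu_{c_j}(h)-\nu_{c_0}(h)|\le2\qquad(h\in\B).
\end{equation}
\end{thm}

The essential feature is that a point shared by several cubes receives a single measure. We deduce the theorem from a statement about the strip $S=\{|\im s|<\pi/4\}$.

\begin{prop}\label{glue}
Let $\Phi:S\to E$ be holomorphic with $r_0:=\sup\|\Phi\|<1$. Let $s_1,\dots,s_I$ be distinct real numbers, $c_i=\Phi(s_i)$, $V=\{c_1,\dots,c_I\}$ and $\theta>0$. There are $F\in\OO$ with $F(\overline\D{}^2)\subset B$ and finitely supported probability measures $\nu_c$ on $\D^2$, $c\in V$, with the following properties. We have $\|F-c\|<\theta$ on $\supp\nu_c$. For each $h\in\B$ there is $H\in H^\infty(S)$ with $\|H\|_\infty\le1$ and $|\nu_{c_i}(h)-H(s_i)|<\theta$ for all $i$.
\end{prop}

We start with one measure for each index $i$ and glue those that belong to the same value, one value at a time.

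\subsection{Systems and wires}

Let $\mathcal K\subset\C^I$ be the set of vectors $(H(s_i))_i$ with $H$ in the closed unit ball of $H^\infty(S)$. A \emph{system} consists of $F\in\OO$ and finitely supported probability measures $\nu_1,\dots,\nu_I$ on $\D^2$. For $V'\subset V$ and $0<\theta<1$, it is \emph{$(V',\theta)$-admissible} if
\begin{enumerate}
\item[(A1)] $\sup_{\D^2}\|F\|<r_0+\theta$, and $\|F-c_i\|<\theta$ on $\supp\nu_i$;
\item[(A2)] for each $h\in\B$ the vector $(\nu_i(h))_i$ has $\ell^\infty$-distance less than $\theta$ from $\mathcal K$, and $|\nu_i(h)-\nu_{i'}(h)|<\theta$ whenever $c_i=c_{i'}\notin V'$.
\end{enumerate}
By Montel's theorem these vectors form a compact set. So admissibility survives small motions of the atoms. It also survives changes of $F$ that are small on compact sets and respect the bound $r_0+\theta$.

A \emph{wire} is a pair $\phi:\D\to\D^2$ of nonconstant inner functions that extend holomorphically across $1$. Its \emph{centre} is $\phi(0)$ and its \emph{end} is $\phi(1)\in\T^2$. A system is \emph{wired over $V'$} if each $\nu_i$ with $c_i\in V'$ is given as a finite sum $\sum\pi_j\delta_{\phi_j(0)}$, where the $\phi_j$ are wires and all the wires used have distinct ends. We give such a wire the \emph{value} $v_j=c_i$. The \emph{cost} is the sum over all wires
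\[
Q=\sum_j\pi_j\int_\T\frac{|F(\phi_j(\zeta))-v_j|^2}{|1-\zeta|^2}\,dm(\zeta).
\]
It is finite exactly when $F(\phi_j(1))=v_j$ for all $j$. Let $\mathbf P(V',\theta)$ be the statement that there are $(V',\theta)$-admissible systems, wired over $V'$, with arbitrarily small cost.

\begin{lem}\label{pert}
Let $F_l\in\OO$ be uniformly bounded. Let $\phi^l_j$ be wires, with $j$ in a fixed finite set, whose ends converge to distinct points $\xi_j$ as $l\to\infty$. Suppose that $F_l(\phi^l_j(1))\to v_j$ and $F_l\circ\phi^l_j\to f_j$ a.e.\ on $\T$. Suppose also that $\phi^l_j$ and $F_l\circ\phi^l_j$ differ from their values at $1$ by at most $K|\zeta-1|$ a.e.\ on $\T$.

Then there are polynomial maps $p_l\to0$ of bounded degree such that the cost of $F_l+p_l$ tends to $\sum\pi_j\int|f_j-v_j|^2|1-\zeta|^{-2}dm$. Let $\Gamma_l\to\Gamma$ be scalar polynomials of bounded degree. If $F_l(\phi^l_j(1))=v_j$ for all $l$ whenever $\Gamma(\xi_j)=0$, then $p_l$ can be taken divisible by $\Gamma_l$.
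\end{lem}

\begin{proof}
Choose $p_l$, or $p_l/\Gamma_l$, by Lagrange interpolation so that $F_l+p_l=v_j$ at the ends. Then apply dominated convergence.
\end{proof}

\begin{lem}\label{start}
$\mathbf P(V,\theta)$ holds for every $\theta$.
\end{lem}

\begin{proof}
Identify $\D^2$ with $\{\operatorname{Re}y_1>0,\ \operatorname{Re}y_2>0\}$ by Cayley transforms, and put $F=\Phi(\frac14(\log y_2-\log y_1))$. On the wire
\[
\phi_i(\zeta)=\frac{1+i\zeta}{1-i\zeta}\,(e^{-2s_i},e^{2s_i})
\]
we have $F\equiv c_i$. Put $\nu_i=\delta_{\phi_i(0)}$. The centres lie on the holomorphic curve $s\mapsto(e^{-2s},e^{2s})$, $s\in S$, so $(\nu_i(h))_i\in\mathcal K$. The map $F$ extends holomorphically across every boundary point of the wires other than $(0,0)$ and $(\infty,\infty)$, in particular across the ends. Now return to $\D^2$ and apply Lemma \ref{pert} to $F((1-1/l)x)$.
\end{proof}

\subsection{Connecting the wires of one value}

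From now on $V'\subset V$ and $c\in V\setminus V'$.

\begin{lem}\label{connect}
Assume $\mathbf P(V'\cup\{c\},\theta)$ and let $\e>0$. There is a $(V'\cup\{c\},\theta)$-admissible system $(G,\nu_i)$, wired over $V'$ with cost less than $\e$, such that:
\begin{enumerate}
\item $G(u)=c$ when $u_1u_2=0$, and no atom or wire meets $\{u_1u_2=0\}$;
\item there are $q\in(0,1]$, a positive continuous density $\varrho$ representing the origin, and, for each $i$ with $c_i=c$, a continuous density $\varrho_i\ge0$ representing $\nu_i$, with
\[
q\varrho_i\le\varrho,\qquad\int_{\T^2}|G-c|^2\varrho\,dm<17q\e.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Start with a system $(F,\nu_i)$ of cost less than $\e$. Each modification below is small enough to keep it admissible with cost less than $\e$. Let $J$ index the wires of value $c$, and let $\xi_j$ denote the ends.

\emph{Step 1: general position.} Rotate the two components of each wire slightly and apply Lemma \ref{pert}. We may then assume that distinct ends have no coordinate in common and that no coordinate of an end is $1$. The polynomial
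\[
\Gamma(x)=(x_1-1)(x_2-1)\prod_{j\in J}(x_1-\xi_{j1})(x_2-\xi_{j2})
\]
does not vanish at the ends of the wires outside $J$.

\emph{Step 2: making $F-c$ divisible by $\Gamma^6$.} The functions
\begin{equation}\label{gamma}
\gamma_l(z)=\frac{l(1-z)}{1+l(1-z)}
\end{equation}
map $\overline\D$ into $\D$, vanish at $1$, and tend to $1$ locally uniformly on $\C\setminus\{1\}$. Put
\[
\beta_l(x)=\gamma_l(x_1)\gamma_l(x_2)\prod_{j\in J}\gamma_l(\overline{\xi_{j1}}x_1)\gamma_l(\overline{\xi_{j2}}x_2).
\]
Let $\sigma$ map $\D$ conformally onto a thin ellipse about $[0,1]$ with a vertex at $1$, with $\sigma(0)=0$ and $\sigma(1)=1$. Define
\[
F_l=c+\sigma(\beta_l^6)(F-c).
\]
If the ellipse is thin enough, convexity gives $\sup\|F_l\|\le r'<r_0+\theta$ for all $l$. We have $F_l\to F$ uniformly near each point of $\overline\D{}^2\setminus\{\Gamma=0\}$, hence a.e.\ on the boundary of each wire. For the wires in $J$, the Lipschitz bound in Lemma \ref{pert} follows from $|F_l-c|\le K|F-c|$. Applying that lemma with $\Gamma_l=\Gamma^6$, we may assume $F=c+\Gamma^6F^\sharp$ with $F^\sharp\in\OO$.

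\emph{Step 3: choosing a new origin.} Let $d\to0$, $r=1-d$ and $o=(r,r)$. Let $\Gamma_d$ be $\Gamma$ with $(x_1-1)(x_2-1)$ replaced by $(x_1-r)(x_2-r)$. In the coordinate $y=i(1+z)/(1-z)$ put $\Theta_d(y)=T\tan(y/T)$, where $T=(1+r)/(1-r)$. This is an inner function of $z$ that omits the value $r$. It tends to the identity near each point of $\overline\D\setminus\{1\}$.

Compose both components of each wire outside $J$ with $\Theta_d$. By Lemma \ref{pert} there are $p_d\to0$ such that
\[
G=c+\Gamma_d^6(F^\sharp+p_d)
\]
has total cost less than $\e$ for small $d$. Now $G=c$ on the two coordinate lines through $o$. For small $d$, no atom and no wire outside $J$ meets these lines.

\emph{Step 4: a representing measure for $o$.} Fix $j\in J$ and put $b=\phi_j(r)$. Then $|b-\xi_j|=O(d)$ and $1-|b_k|\asymp d$. The Blaschke factor $B_a(z)=\frac{|a|}a\frac{a-z}{1-\bar az}$ satisfies
\begin{equation}\label{bl}
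|1-B_a(z)|\le\frac{2(1-|a|)}{|1-\bar az|}\qquad(|z|\le1).
\end{equation}
Let $\Delta_1$ and $\Delta_2$ be the analytic discs, parametrized by $x_1$ and $x_2$ respectively, with equations
\[
B_r(x_2)=-B_r(x_1)B_{b_1}(x_1),\qquad B_{b_1}(x_1)=-B_r(x_2)B_{b_2}(x_2).
\]
The first passes through $o$ and $(b_1,r)$, the second through $(b_1,r)$ and $b$. Their boundaries lie in $\T^2$.

On $\partial\Delta_1$, either $x_1$ is within $\sqrt d$ of $1$ or of $\xi_{j1}$, or \eqref{bl} gives $B_r(x_2)=-1+O(\sqrt d)$. In the second case \eqref{bl} gives $|x_2-r|\le2d$. The same reasoning applies to $\Delta_2$. So $\Gamma_d=O(\sqrt d)$ and $|G-c|^2=O(d^6)$ on both boundaries.

The Poisson kernels satisfy $P_a\ge\frac14(1-|a|)(1-|a'|)P_{a'}$. Hence there is $\kappa\asymp d^2$, independent of $j$, such that
\[
\mu_j=(\Delta_1)_*\big((P_r-\kappa P_{b_1})m\big)+\kappa(\Delta_2)_*\big((P_r-\kappa P_{b_2})m\big)+\kappa^2(\phi_j)_*(P_rm)
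\]
is a positive measure. It represents $o$, since the values at $(b_1,r)$ and $b$ cancel. Put $\Pi=\sum_{j\in J}\pi_j$, $\mu=\Pi^{-1}\sum_{j\in J}\pi_j\mu_j$ and $q=\kappa^2d/(2\Pi)\asymp d^5$. Since $d/2\le P_r(\zeta)\le8d|1-\zeta|^{-2}$, we get for small $d$
\[
\mu\ge q\sum_{j\in J}\pi_j(\phi_j)_*m,\qquad\int|G-c|^2d\mu\le O(d^6)+16q\e<17q\e.
\]
If $c_i=c$, the part of $\sum\pi_j(\phi_j)_*m$ that comes from the wires of $\nu_i$ represents $\nu_i$.

Fix $d$ and move $o$ to the origin by an automorphism of $\D^2$. Then discard the wires in $J$, and convolve the measures on $\T^2$ with the product Poisson kernel of radius $s<1$. This gives $\varrho$ and $\varrho_i$, provided that we multiply by $s$ the atoms of those $\nu_i$ with $c_i=c$. For $s$ near $1$ all the required properties hold.
\end{proof}

\subsection{Repeating the system at many scales}

\begin{lem}\label{repeat}
If $\theta<1/2$, then $\mathbf P(V'\cup\{c\},\theta)$ implies $\mathbf P(V',2\theta)$.
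\end{lem}

\begin{proof}
Choose a scalar polynomial $L$ on $E$ with $L(c)=1$ and $L=0$ on $V'$. Choose $\delta>0$ so small that $|c-v|\ge4\delta$ for $v\in V'$ and, on the ball $2\overline B$,
\[
3\delta|L|<\theta,\qquad3\delta|L(y)-L(y')|\le|y-y'|.
\]
Note that $\delta$ is fixed before $\e$. Let $\e>0$ satisfy $68(9\theta^{-2}+1)\e<\delta^2/4$, and take $G,\nu_i,q,\varrho,\varrho_i$ from Lemma \ref{connect}. Put $N=\lceil9/(\theta^2q)\rceil$.

We choose integers $n_1\ll\dots\ll n_N$ and maps $F_0\equiv c,F_1,\dots,F_N$. Below, $o(1)$ denotes a quantity that can be made as small as we please, uniformly in $h\in\B$, by taking each $n_k$ large after the earlier choices. Put $R_0=1$ and $R_k(x)=R_{k-1}(x)\varrho(x^{n_k})$, so that $\int R_k\,dm=1+o(1)$.

\emph{The $k$-th step.} Write $F=F_{k-1}$, $n=n_k$, and $\tau=F-c$ on $\T^2$. Take smooth $\chi,\alpha_k:\T^2\to[0,1]$, independent of $n$, with
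\[
\chi=\begin{cases}1,&|\tau|\le2\delta,\\0,&|\tau|\ge3\delta,\end{cases}\qquad
\alpha_k=\begin{cases}1,&|\tau|\le\delta,\\0,&|\tau|\ge3\delta/2.\end{cases}
\]
For $x\in\T^2$ and $u\in\overline\D{}^2$ define
\begin{align*}
\Psi(x,u)&=(1-\chi(x))F(x)+\chi(x)\big[G(u)+\tau(x)L(G(u))\big]\\
&=F(x)+\chi(x)\,(G(u)-c)+(\chi\tau)(x)\,(L(G(u))-1).
\end{align*}
The term $\tau L(G)$ makes $\Psi=F$ on the axes $u_1u_2=0$. At the same time it keeps $\Psi=v$ wherever $\chi=1$ and $G=v\in V'$.

In the second line put $u=x^n$ and truncate the Fourier series of $\chi$ and $\chi\tau$ to frequencies $|l_1|,|l_2|\le n/2$. Call the result $F^*$. It belongs to $\OO$, because $G(x^n)-c$ and $L(G(x^n))-1$ are divisible by $(x_1x_2)^n$. The difference $F^*(x)-\Psi(x,x^n)$ is $O(n^{-\infty})$ in $C^1(\T^2)$. For fixed $l$ we have $\sup_{0\le t\le1}|t^{n+l}-t^n|\to0$. Hence, uniformly for $x\in\T^2$ and $t\in[0,1]^2$,
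\begin{equation}\label{inside}
F^*(tx)=F(tx)-F(x)+\Psi(x,(tx)^n)+o(1).
\end{equation}
If $t$ is near $(1,1)$, then $F(tx)-F(x)$ is small. Otherwise $\Psi(x,(tx)^n)-F(x)$ is small. Therefore $F^*\to F$ locally uniformly in $\D^2$, and
\begin{equation}\label{range}
\sup\|F^*\|\le\max\big(\sup\|F\|,\ \sup\|G\|+3\delta\sup\nolimits_{2\overline B}|L|\big)+o(1).
\end{equation}

Put $\beta_k=\alpha_kR_{k-1}$. Let $e^{i\Lambda}$ be an atom of $\nu_i$ of mass $\pi$. For each $\omega\in U_n$ with $\beta_k(\omega)>0$, place an atom of mass $\pi\beta_k(\omega)/n^2$ at $\omega e^{i\Lambda/n}$. If the original atom is the centre of a wire $e^{i\Lambda(\zeta)}$, take $\Lambda=\Lambda(0)$ and attach the wire $\omega e^{i\Lambda(\zeta)/n}$. These logarithms exist by Lemma \ref{connect}(1). We obtain measures $\nu_i^k$, all of the same mass $M_k=\int\beta_k\,dm+o(1)$.

The new ends lie in $\{|\tau|\le2\delta\}$ and are separated by at least a constant times $1/n$. The ends from earlier steps lie in $\{|\tau|\ge4\delta\}$, because $F$ has the prescribed values there. At every end, old or new, $\Psi(x,x^n)$ has the prescribed value. So $F^*$ has it up to $O(n^{-\infty})$. There are $O(n^2)$ ends $\xi$, and the polynomial
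\[
\big((1+\overline{\xi_1}x_1)(1+\overline{\xi_2}x_2)/4\big)^{n^3}
\]
equals $1$ at $\xi$ and is exponentially small at the other ends. Adding a combination of these polynomials to $F^*$, we get $F_k$ with exactly the prescribed values and $\|F_k-F^*\|_{C^1}=O(n^{-\infty})$.

\emph{The masses.} Let $u_k=\int\min(|F_k-c|,\delta)^2R_k\,dm$. Then
\[
u_k=\iint\min(|\Psi(x,u)-c|,\delta)^2\varrho(u)R_{k-1}(x)\,dm(u)\,dm(x)+o(1).
\]
Where $|\tau(x)|\ge\delta$, the integral in $u$ is at most $\delta^2$. Elsewhere we use that $\varrho$ represents the origin and that $|\Psi-F|\le2|G-c|$. The integral in $u$ is then at most
\[
|\tau(x)|^2+\int|\Psi(x,u)-F(x)|^2\varrho(u)\,dm\le|\tau(x)|^2+68q\e.
\]
Thus $u_k\le u_{k-1}+68q\e+o(1)$. The choices of $N$ and $\e$ give $u_k<\delta^2/4$ for all $k\le N$. It follows that $M_k\ge1/2$.

The new system is
\[
\tilde F=F_N,\qquad\tilde\nu_i=\sum_k\nu_i^k\Big/\sum_kM_k .
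\]

\emph{The cost.} Let $Q^\delta$ be the cost with $|F-v_j|$ replaced by $\min(|F-v_j|,\delta)$, computed before dividing by $\sum M_k$. In the $k$-th step all wires satisfy $|\phi(\zeta)-\phi(1)|\le K|\zeta-1|$ with $K$ independent of $n$. Also $F_k(x)-\Psi(x,x^n)$ vanishes at the ends and is $o(1)$ in $C^1(\T^2)$. So we may compute $Q^\delta$ with $\Psi(x,x^n)$, up to an error $o(1)$.

On an old wire of value $v$ we have $\min(|\Psi-v|,\delta)\le\min(|F-v|,\delta)$, since $\Psi=F$ unless $|F-c|<3\delta$. On a new copy of a wire $\phi=e^{i\Lambda}$ of value $v$, we have $|\Psi-v|\le2|G\circ\phi-v|$ wherever $\chi=1$, since $L(v)=0$. The copy leaves $\{\chi=1\}$ only where $|\Lambda(\zeta)|\gtrsim n$. That is a set of measure $o(1)$ at a fixed distance from $\zeta=1$.

So $Q^\delta$ grows by at most $4\e M_k+o(1)$ in the $k$-th step. The cost of the new system is therefore at most $K_E\delta^{-2}\e$, where $K_E$ depends only on the two norms. This is arbitrarily small.

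\emph{Admissibility.} The bound on $\tilde F$ in (A1) follows from \eqref{range}. At the copy $\omega e^{i\Lambda/n}$ of an atom $a$ of $\nu_i$, \eqref{inside} gives $F_k=G(a)+\tau(\omega)L(G(a))+o(1)$. Later steps change this value by $o(1)$. This proves (A1) with $2\theta$.

Let $h\in\B$, and let $H_k$ be given by Lemma \ref{avg} for $\beta_k$ and $n_k$. By \eqref{avga},
\[
\tilde\nu_i(h)=\nu_i(H)+o(1)\quad\text{for all }i,\qquad\text{where }H=\sum_kH_k\Big/\sum_k\int\beta_k\,dm\ \in\B .
\]
So the conditions in (A2) that held before still hold. It remains to treat $c_i=c_{i'}=c$.

Put $\psi=(\varrho_i-\varrho_{i'})/\varrho$. Then $\int\psi\varrho\,dm=0$, $|\psi|\le1/q$ and $\int\psi^2\varrho\,dm\le2/q$. Let $S_k(x)=\sum_{l\le k}\alpha_l(x)\psi(x^{n_l})$. By \eqref{avga}, \eqref{avgb} and then \eqref{avgc},
\begin{align*}
\nu^k_i(h)-\nu^k_{i'}(h)&=\int h(x)\beta_k(x)(\psi\varrho)(x^{n_k})\,dm+o(1)\\
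&=\int hS_kR_k\,dm-\int hS_{k-1}R_{k-1}\,dm+o(1).
\end{align*}
Since $\int\psi\varrho\,dm=0$, we also have
\[
\int S_k^2R_k\,dm\le\int S_{k-1}^2R_{k-1}\,dm+2/q+o(1).
\]
Summing over $k$ and using the Cauchy--Schwarz inequality, we obtain
\[
|\tilde\nu_i(h)-\tilde\nu_{i'}(h)|\le\frac{(2N/q)^{1/2}}{N/2}+o(1)=\Big(\frac8{Nq}\Big)^{1/2}+o(1)<\theta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{glue}]
Apply Lemma \ref{start}, and then Lemma \ref{repeat} once for each point of $V$. This gives $(\emptyset,\theta')$-admissible systems for every small $\theta'$. Take $\theta'<\min(\theta/2,1-r_0)$, and let $\nu_c$ be any one of the $\nu_i$ with $c_i=c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cubes}]
For each cube write $c(t)=c_0+\sum t_j(c_j-c_0)$. Consider the discs $s\mapsto c(t+st')$ with $t,t'$ as in Lemma \ref{bohr}, marked at rational points $s\in(-1,1)$. By that lemma, Montel's theorem and a diagonal argument, we can select finitely many discs $\Phi_l$, finitely many marked points on each, and $\theta'>0$ with the following property. The marked values include all points of the cubes. Any function $a$ of the marked values which, along each $\Phi_l$, is within $\theta'$ of a holomorphic function bounded by $1$ satisfies $\sum_j|a(c_j)-a(c_0)|\le2$ for every cube.

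Recall that $\tanh$ maps $S$ conformally onto $\D$. For large $R$ put
\[
\Phi(s)=\sum_l\frac{\Phi_l(\tanh(s-lR^2))}{\cosh((s-lR^2)/R)}.
\]
As $R\to\infty$ we have $\sup_S\|\Phi\|\le\max_l\sup_\D\|\Phi_l\|+o(1)$, which is less than $1$. For each marked point $s$ of $\Phi_l$ we have $\Phi(lR^2+\operatorname{artanh}s)=\Phi_l(s)+o(1)$. These points of $S$ are fixed in number and uniformly separated, so their interpolation constant stays bounded. Adding a map of norm $o(1)$ therefore makes the values exact. Now apply Proposition \ref{glue} with $\min(\theta,\theta')$, and take $a(c)=\nu_c(h)$.
\end{proof}

\section{A matrix ball with a bidisc attached}

We return to Example \ref{ex}. Let $\mathfrak D=\{\|Z\|<1\}\subset\C^3$, so that $\mathfrak D\times\overline\D{}^2\subset\W$. The Cayley transform
\[
X(Z)=i(I+Z)(I-Z)^{-1},\qquad Z(X)=I-2i(X+iI)^{-1},
\]
identifies $\mathfrak D$ with the symmetric matrices $X$ with $\im X>0$. We have
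\begin{equation}\label{cay}
\im X(Z)=(I-Z)^{-1}(I-ZZ^*)(I-Z^*)^{-1}\ge\tfrac12(1-\|Z\|)I .
\end{equation}
Also $Z(X)$ is $2$-Lipschitz on $\{\im X\ge0\}$, because $\|(X+iI)^{-1}\|\le1$ there.

\begin{prop}\label{quant}
There is an absolute constant $\e_0\in(0,1)$ with the following property. Let $C\ge1$, $\eta>0$ and an open neighbourhood $U\subset\C^2$ of $(1,1)$ be given. Then there are $f\in H^\infty(\W)$ and a finite set $Y\subset U\cap\D^2$ such that:
\begin{enumerate}
\item $|f|\le26$, $|f|\le\eta$ where $w\notin U$, and $|f|\le K|w_1-1|$ for some $K$;
\item if $\tilde f\in H^\infty(\W)$ and $|\tilde f-f|\le\e_0/C$ on $\mathfrak D\times Y$, then \eqref{bez} with $\tilde f$ in place of $f$ has no holomorphic solution with all $|g_k|\le C$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\e=\e_0/C$. In this proof the constants in $O(\cdot)$ are absolute. We write real symmetric matrices as $x=(x_{11},x_{12},x_{22})\in\R^3$. Let
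\[
k(x)=\frac{\mathbf 1_{\{|x_{12}|<\e\}}}{2\pi^2\e\,(1+x_{11}^2)(1+x_{22}^2)},\qquad
k_t(x)=k(x_{11},\,x_{12}+tx_{11},\,x_{22}-t^2x_{11}).
\]
Then $\int k\,dx=1$. Choose an integer $m_0\ge1$ such that $\|k_t-k\|_{L^1}<\e$ for $0<t<1/m_0$.

\emph{The cubes.} Fix an integer $M'>4C$ and put $M=2M'$. Define column vectors $a_j=(1,m_0+j)^T$ for $j\le M'$ and $a_j=(m_0+j,1)^T$ for $M'<j\le M$. Any three of the forms $\xi_j(X)=a_j^TXa_j$ are independent, by Vandermonde's determinant. Let $P$ be the polynomial given by Lemma \ref{ridge}.

Let $E$ be the span of the functions $e^{il\xi_j(X)}$, $1\le l\le\deg P$, with the supremum norm over real $X$. For $e\in E$, the maximum principle for $\zeta\mapsto e(\operatorname{Re}X+\zeta\im X)$ gives $|e(X)|\le\|e\|$ when $\im X\ge0$. By \eqref{cay}, there is also a constant $K_E$ with
\begin{equation}\label{decay}
|e(nX(Z))|\le K_E\|e\|\,e^{-n(1-\|Z\|)/2}\qquad(n\ge1).
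\end{equation}

Let $s\mapsto[s]$ round $\R/2\pi\Z$ to a finite grid so fine that
\[
|P(e^{-is}u)-P(e^{-i[s]}u)|\le\min\big(\e,1/(2M)\big)\qquad(|u|\le1).
\]
For $x\in\R^3$ define $c_j(x)\in E$ by
\[
c_j(x)(X)=P\big(e^{i(\xi_j(X)-[\xi_j(x)])}\big),\qquad1\le j\le M,
\]
and let $c_0(x)$ be their mean. Only finitely many tuples $(c_0(x),\dots,c_M(x))$ occur. Note that $c_j(x)$ depends only on $\xi_j(x)$.

By Lemma \ref{ridge}, translated by $x$, we have $\sum_j|c_j(x)(X)-c_0(x)(X)|\le6$ for real $X$. So each tuple is a cube in the ball of radius $26$ in $E$. Theorem \ref{cubes} gives a map $F$ with $\|F\|<26$ on $\overline\D{}^2$, and measures $\nu_c$ that satisfy \eqref{cube} and $\|F-c\|<\e$ on $\supp\nu_c$.

\emph{The function $f$.} Let $\chi$ be a power of $(1+w_1)(1+w_2)/4$ so high that $26|\chi|<\eta$ on $\overline\D{}^2\setminus U$. Apply an automorphism of $\D^2$ to $F$ and the measures; this preserves \eqref{cube}. We choose it so that $Y=\bigcup\supp\nu_c$ lies in $U$, within $\e$ of $(1,1)$, and so near $(1,1)$ that $\chi$ is as close to $1$ on $Y$ as we wish. Multiply $F$ by $\chi(w)\gamma_l(w_1)$, with $\gamma_l$ from \eqref{gamma} and $l$ large, and approximate by polynomials.

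We may thus assume that $F$ is a polynomial divisible by $w_1-1$, with $\|F-c\|<2\e$ on $\supp\nu_c$. We may also assume that $\|F\|<26$ on $\overline\D{}^2$ and $\|F\|<\eta$ on $\overline\D{}^2\setminus U$. These two bounds persist on the closed bidisc of some radius $1+\delta$. Define
\[
f(Z,w)=F(w)\big(nX(Z)\big).
\]
At a point of $\W$ with $\max|w_j|>1+\delta$ we have $1-\|Z\|>\delta$. There $|f|\le\min(\eta,1)$ for large $n$, by \eqref{decay}. This proves (1).

\emph{The obstruction.} Suppose that $g_1,\dots,g_6$ solve \eqref{bez} for $\tilde f$ and are bounded by $C$. For a small $y\in(0,\e)$ and $0\le j\le M$ put
\[
G_j^{(l)}(x)=\int g_l\big(Z(x+iyI),w\big)\,d\nu_{c_j(nx)}(w),\qquad l=1,2.
\]
Applying \eqref{cube} to $g_1$ as a function of $w$, we get
\begin{equation}\label{sum}
\sum_{j=1}^M|G_j^{(1)}(x)-G_0^{(1)}(x)|\le2C\qquad\text{for every }x .
\end{equation}

Let $j\ge1$ and $w\in\supp\nu_{c_j(nx)}$. If $y$ is small enough, then
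\[
f(Z(x+iyI),w)=P\big(e^{i(\xi_j(nx)-[\xi_j(nx)])}e^{-ny|a_j|^2}\big)+O(\e)=1+O(\e).
\]
Put $b(t)=(t-i)/(t+i)$. On the support of $k$ we have $Z(x+iyI)=\operatorname{diag}(b(x_{11}),b(x_{22}))+O(\e)$. Since also $w_1-1$ and $w_2-1$ are $O(\e)$, equation \eqref{bez} gives
\[
b(x_{11})G^{(1)}_j(x)+b(x_{22})G^{(2)}_j(x)=1+O(\e_0)
\]
on that support. Define
\[
A_j=\int b(x_{11})G_j^{(1)}k\,dx,\qquad A_j'=\int b(x_{22})G_j^{(2)}k\,dx .
\]
Then $A_j+A_j'=1+O(\e_0)$ for $j\ge1$.

Let $1\le j\le M'$, $t=1/(m_0+j)$ and $v=(1,-t,t^2)$. The matrix $v$ is positive semidefinite and $\xi_j(v)=0$. So the measure $\nu_{c_j(nx)}$ is constant along each line $x+\R v$. Hence $s\mapsto G_j^{(1)}(x+sv)$ extends to a bounded holomorphic function on the upper half-plane. Along such a line, $b(x_{11})k_t(x)$ is a constant multiple of $(x_{11}+i)^{-2}$. Cauchy's theorem gives
\[
\int b(x_{11})G_j^{(1)}k_t\,dx=0,
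\]
and so $|A_j|\le C\e=\e_0$.

For $j>M'$, the same argument with $x_{11}$ and $x_{22}$ exchanged gives $|A_j'|\le\e_0$. Thus $A_j=1+O(\e_0)$ for these $j$. If $\e_0$ is small, then $|A_j-A_{j+M'}|\ge1/2$ for $1\le j\le M'$. But \eqref{sum} gives $\sum_{j=1}^M|A_j-A_0|\le2C$. Hence $M'\le4C$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{quant} for $k=1,2,\dots$, with $C=k$, $\eta_k=2^{-k-1}\e_0/k$ and neighbourhoods $U_k$ decreasing to $(1,1)$. Call the results $f_k$ and $Y_k$. We choose $U_{k+1}$ so small that it misses $Y_k$ and that $\sum_{i\le k}|f_i|\le\eta_{k+1}$ where $w\in U_{k+1}$. This is possible because $|f_i|\le K_i|w_1-1|$.

Where $w\in U_k\setminus U_{k+1}$ we have
\[
\sum_{i\ne k}|f_i|\le\sum_{i\ge k}\eta_i\le\e_0/k .
\]
Where $w\notin U_1$ the whole sum is at most $\e_0$, and where $w=(1,1)$ all terms vanish. So $f=\sum f_k$ is holomorphic, $|f|\le27$ and $f(p)=0$. Moreover $|f-f_k|\le\e_0/k$ on $\mathfrak D\times Y_k$. Hence \eqref{bez} has no solution bounded by $k$, for any $k$.

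The coordinates centred at $p$, together with $1-f$, therefore lie in a maximal ideal. The corresponding character proves (2), and (2) implies (1).

For (3), suppose the maximal ideal $\mathfrak m$ of $A(\W)$ at $p$ has $N$ generators. The associated map $A(\W)^N\to\mathfrak m$ is onto, and it stays onto under small perturbations. Since $\W$ is convex, polynomials are dense in $A(\W)$. So we may take the generators to be polynomials vanishing at $p$. Then $\mathfrak m$ is generated by the centred coordinates, with a uniform bound by the open mapping theorem. Apply this to $f(p+t(\,\cdot\,-p))$ and let $t\uparrow1$. Montel's theorem puts $f$ in the ideal of $H^\infty(\W)$ generated by the centred coordinates, contrary to (1).

On $\W\times\D^{n-5}$ use the point $(p,0)$ and the same $f$. A solution of the corresponding equation would restrict to a solution of \eqref{bez} on $\W\times\{0\}$. So the same conclusions follow.
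\end{proof}

\end{document}
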